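\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{N-1}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\lifespan}{LifeSpan}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}
\Large{\bf Blowup of small solutions to the focusing wave equation\\
below the Strauss exponent in all high dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\footnotesize {\bf Abstract.}
We study small compactly supported solutions of
\[
\pa_t^2u-\Delta u+V_0|x|^{-1}\pa_tu=|u|^{p-1}u\qquad\text{in }\R^N\times(0,T).
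\]
The known proofs of blowup up to the Strauss exponent $p_0(N)$ need a nonnegative right-hand side. For the nonlinearity above and $N\geq4$, this property is lost. We show that sufficiently strong damping, $V_0\geq N-3$, restores it for radial solutions. The main result treats the classical case $V_0=0$. For every $N\geq4$ and every $1<p<p_0(N)$ there is an open set of smooth compactly supported data whose small multiples all blow up, and we determine the exact order of their lifespan. Hence $p_0(N)$ is the critical exponent of the focusing wave equation in every dimension. The proof replaces positivity by a cascade of angular oscillations along the light cone.}
\end{quote}

\section{Introduction}

We consider the initial value problem
\begin{equation}\label{nw}
\begin{cases}
\pa_t^2u-\Delta u+V_0|x|^{-1}\pa_tu=F(u):=|u|^{p-1}u,&(x,t)\in\R^N\times(0,T),\\
u(x,0)=\ep f(x),\quad \pa_tu(x,0)=\ep g(x),&x\in\R^N,
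\end{cases}
\end{equation}
where $V_0\geq0$, $\ep>0$ is small, and $f,g$ are real, smooth and supported in $\overline{B(0,1)}$. For $V_0=0$ this is the focusing Hamiltonian wave equation. Let $p_0(n)$ be the positive root of
\[
\gamma(n;p)=2+(n+1)p-(n-1)p^2 .
\]

For $V_0=0$, Strauss \cite{St} conjectured that $p_0(N)$ separates blowup from global existence of small solutions. Global existence for $p_0(N)<p\leq\frac{N+3}{N-1}$ is due in general dimension to Georgiev--Lindblad--Sogge \cite{GLS} and Tataru \cite{Ta}. It does not depend on the sign of the nonlinearity. Blowup for $p\leq p_0(N)$ was proved for the nonlinearity $|u|^p$ by John \cite{J}, Glassey \cite{Gl}, Sideris \cite{Si}, Schaeffer \cite{Sc}, Yordanov--Zhang \cite{YZ} and Zhou \cite{Z}.

Ikeda--Sobajima \cite{IS} extended the test function method of Zhou--Han \cite{ZH} to the damping $V_0|x|^{-1}$. Again for $|u|^p$, they obtained blowup when $\frac N{N-1}<p\leq p_0(N+V_0)$ and $V_0<V_*=\frac{(N-1)^2}{N+1}$. Further blowup results are in \cite{DKS,LLTW}, and global existence with critical damping is studied in \cite{So,AMW}.

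All these blowup proofs use that $|u|^p\geq0$. If $V_0=0$ and $N\leq3$, the fundamental solution is nonnegative, so suitable data give $u\geq0$ and the results apply to \eqref{nw}. If $N\geq4$, the fundamental solution changes sign. Blowup for \eqref{nw} is then known for data of negative energy \cite{Le}, which are large. Positive radial solutions are also available for slowly decaying data \cite{RTUW}, which are not compactly supported. To our knowledge it has remained open whether $p_0(N)$ is the critical exponent for \eqref{nw} with $V_0=0$ in any dimension $N\geq4$.

Our first assertion is that enough damping removes the difficulty.

\begin{proposition}\label{prop:pos}
Let $N\geq3$, $V_0\geq N-3$ and $p>1$, with $p<\frac{N-2}{N-4}$ if $N\geq5$. Let $f=0$, and let $g\geq0$ be radial. Then the $H^2$-solution of the problem with nonlinearity $|u|^p$, given by \cite[Proposition 1.1]{IS}, is nonnegative. In particular, it solves \eqref{nw}.
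\end{proposition}

Since $N-3<V_*$, the lifespan estimates of \cite{IS} therefore hold for \eqref{nw} when $N-3\leq V_0<V_*$. No such reduction is available for $V_0=0$ and $N\geq4$, which is the main subject of this paper.

\begin{definition}
Let $V_0=0$ and $1<p<\frac{N+2}{N-2}$. We write $u_\ep$ for the maximal solution of \eqref{nw} with $(u_\ep,\pa_tu_\ep)$ continuous in $H^1\times L^2$, and $\lifespan(u_\ep)$ for its existence time.
\end{definition}

We recall that $u_\ep$ is unique, conserves the energy, is supported in $|x|\leq1+t$, and can be continued as long as its $H^1\times L^2$ norm is bounded (see \cite{GV}).

\begin{theorem}\label{main}
Let $V_0=0$, $N\geq4$ and $1<p<p_0(N)$. There is a nonempty set $\mathcal O$ of smooth data supported in $\overline{B(0,1)}$, open in the $C^\infty$ topology, with the following property. For every $(f,g)\in\mathcal O$ there are $c,C,\ep_0>0$ such that
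\[
c\,\ep^{-2p(p-1)/\gamma(N;p)}\leq\lifespan(u_\ep)\leq C\ep^{-2p(p-1)/\gamma(N;p)},
\qquad 0<\ep<\ep_0 .
\]
The lower bound holds for all smooth data supported in $\overline{B(0,1)}$.
\end{theorem}

Combined with \cite{GLS}, this identifies $p_0(N)$ as the critical exponent of the focusing wave equation for every $N\geq4$.

\begin{remark}
Here is the idea. At the scale of the lifespan, the nonlinearity of the free wave acts as a source carried by the light cone, as in Lindblad's analysis in three dimensions \cite{Li}. This source produces a homogeneous wave of degree $-\beta_0$, where $\beta_0=\frac{N-1}2p-1$. John's iteration \cite{J} would now replace $\beta$ by $p\beta-2$ repeatedly, but comparing successive iterates requires positivity.

Instead we let the density of the source oscillate rapidly in the angle. The wave is then confined to a thin layer, where it is perturbative. Its nonlinearity nevertheless has a nonzero average, which is a new source on the cone and produces a wave of degree $-(p\beta-2)$. The density of this new source can be prescribed almost arbitrarily, so the step can be repeated. For $p<p_0(N)$ the exponents $\beta$ tend to $-\infty$, and after finitely many steps we reach an explicit blowup solution.
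\end{remark}

\begin{remark}
The endpoint $p=p_0(N)$ of Theorem \ref{main} and the range $0<V_0<N-3$ are not treated. The data we construct are nonradial, and we do not claim that $\mathcal O$ is dense.
\end{remark}

Section 2 develops a solution theory in the light cone that is stable when sources concentrate on its boundary. Section 3 constructs the homogeneous waves and the oscillating densities. Section 4 contains the proofs of Theorem \ref{main} and Proposition \ref{prop:pos}.

\section{Solvability of the nonlinear problem in the light cone}

Until Section 4.3 we assume $V_0=0$, $N\geq4$ and $1<p<p_0(N)$. Then $p<2$, so
\begin{equation}\label{holder}
|F'(u)-F'(v)|\leq p|u-v|^{p-1}.
\end{equation}
Put $M=\frac{N-1}2$, $q=p+1$ and $q_c=\frac{2(N+1)}{N-1}$, so that $2<q<q_c$. Set
\[
d=\frac{N+1}q-M\in(0,1),\qquad a_*=M-\frac Nq=\frac1q-d,\qquad
\mu=\frac1q-pa_*=\frac{\gamma(N;p)}{2q}>0 .
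\]
The condition $\gamma(N;p)>0$ is equivalent to each of the inequalities
\begin{equation}\label{sub}
\beta_0:=Mp-1<M+\frac1p,\qquad \beta_0<\frac2{p-1}.
\end{equation}

We write $\C=\{|x|<t\}$, $\C_T=\C\cap\{t<T\}$, $Q=t^2-|x|^2$ and $S=t\pa_t+x\cdot\nabla$. Let $E$ be the forward fundamental solution of $\Box=\pa_t^2-\Delta$. Functions on $\C_T$ are extended by zero to $\{t<T\}$, and derivatives are taken there in the sense of distributions.

\subsection{Weighted estimates and thin sources}

We use Tataru's weighted Strichartz estimate \cite{Ta}, which is the scale-invariant form of the estimate in \cite{GLS}. If $a<a_*$ and $G$ is supported in $\overline\C$, then
\begin{equation}\label{tat}
\|Q^a\,E*G\|_{L^q}\leq C\|Q^{a+d}G\|_{L^{q'}} .
\end{equation}

Let $a=a_*-\sigma$ with a small $\sigma>0$, to be fixed in Lemma \ref{lem:thin}, and put
\[
a_1=d+(2-p)a=a_*+\mu-(2-p)\sigma=\frac1{pq}+\frac{p-1}p\mu-(2-p)\sigma .
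\]
For small $\sigma$ we have $a>-1/q$ and $a_1>\max\{a_*,\frac1{pq}\}$. For $0<T\leq1$ define
\[
\|w\|_{X_T}=\|Q^aw\|_{L^q(\C_T)},\qquad \|v\|_{Y_T}=\|Q^{a_1}v\|_{L^q(\C_T)} .
\]
Then $X_T\subset Y_T\cap L^1(\C_T)$. Since $(p-1)a_1+a\leq(p-1)a+a_1=a+d$, H\"older's inequality and \eqref{tat} give
\begin{equation}\label{bil}
\begin{aligned}
|G|\leq|v|^{p-1}|w|&\ \Longrightarrow\ \|E*G\|_{X_T}\leq C\|v\|_{Y_T}^{p-1}\|w\|_{X_T},\\
|G|\leq|w|^{p-1}|v|&\ \Longrightarrow\ \|E*G\|_{X_T}\leq C\|w\|_{X_T}^{p-1}\|v\|_{Y_T}.
\end{aligned}
\end{equation}

Put $\|V\|_*=\|Q^{(p-1)a_1}V\|_{L^{q/(p-1)}(\C_T)}$ and $A_Vw=E*(Vw)$. The norm of $A_V$ on $X_T$ is at most $C\|V\|_*$. Divide $(0,T)$ into finitely many intervals on each of which $\|V\|_*$ is small. Since $A_V$ is causal, it follows that
\begin{equation}\label{inv}
I-A_V\text{ is invertible on $X_T$, and its inverse is continuous in $V$ for }\|\cdot\|_* .
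\end{equation}
By \eqref{holder}, $\|F'(u)-F'(v)\|_*\leq p\|u-v\|_{Y_T}^{p-1}$.

We also need to estimate sources for which the right-hand side of \eqref{tat} is large. For dyadic numbers $\ell\leq\tau\leq1$ put
\[
D_{\tau,\ell}=\{\tau/2<t\leq\tau,\ \ell/2<t-|x|\leq\ell\},\qquad
\|G\|_Z=\sup_\tau\ \tau^{Mp}\sum_{\ell\leq\tau}\ell\,\|G\|_{L^\infty(D_{\tau,\ell})}.
\]

\begin{lemma}\label{lem:thin}
If $\sigma$ is sufficiently small, then $G\mapsto E*G$ is a compact operator from $Z$ to $X_1$.
\end{lemma}

\begin{proof}
Let $\|G\|_Z\leq1$ and $G_\tau=G\,1_{\{\tau/2<t\leq\tau\}}$. Since $\|G_\tau\|_{L^1}\leq C\tau^{N-Mp}$ and $Mp<N$, we have $G=\sum_\tau G_\tau$ in $L^1$. Define
\[
R_{\tau,\ell}(x,t)=\frac{1_{\{\ell<t-|x|\leq2\ell\}}}{\ell}\int_{|x|}^{|x|+\ell}G_\tau(x,s)\,ds,
\qquad
G_{\tau,\ell}=G\,1_{D_{\tau,\ell}}+R_{\tau,\ell/2}-R_{\tau,\ell}.
\]
Then $G_\tau=R_{\tau,\tau}+\sum_{\ell\leq\tau}G_{\tau,\ell}$ in $L^1$. The function $G_{\tau,\ell}$ is supported where $\tau/2\leq t\leq3\tau$ and $\ell/2\leq t-|x|\leq2\ell$. It satisfies
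\[
|G_{\tau,\ell}|\leq C\tau^{-Mp}\ell^{-1},\qquad \int G_{\tau,\ell}(x,t)\,dt=0 .
\]
The support has measure $O(\ell\tau^N)$, and $Q\approx\ell\tau$ on it. Hence \eqref{tat} yields
\begin{equation}\label{at1}
\|E*G_{\tau,\ell}\|_{X_1}\leq C\ell^{-\sigma}\tau^{\mu-\sigma},
\qquad \|E*R_{\tau,\tau}\|_{X_1}\leq C\tau^{\mu-2\sigma}.
\end{equation}

Next we use the cancellation. We can write $G_{\tau,\ell}=\pa_tH$, where $H$ is supported in the same region and
\[
\|H\|_{L^1_tL^2_x}\leq C\tau^{-Mp}\ell^{1/2},\qquad
\|G_{\tau,\ell}\|_{L^1_tL^2_x}\leq C\tau^{-Mp}\ell^{-1/2}.
\]
Let $w=E*G_{\tau,\ell}=\pa_tE*H$. The energy inequality gives $\|w\|_{L^\infty_tL^2_x}\leq C\tau^{-Mp}\ell^{1/2}$. Now apply the Strichartz inequality $\|e^{it|\nabla|}\phi\|_{L^{q_c}}\leq C\|\phi\|_{\dot H^{1/2}}$, using $H$ for spatial frequencies below $1/\ell$ and $G_{\tau,\ell}$ for the others. This gives $\|w\|_{L^{q_c}}\leq C\tau^{-Mp}$. Since $\frac1q=\frac d2+\frac{1-d}{q_c}$, we get $\|w\|_{L^q(\C_1)}\leq C\tau^{-Mp}\ell^{d/2}$. On the support of $w$ we have $Q\geq\ell\tau/4$. Therefore
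\begin{equation}\label{at2}
\|E*G_{\tau,\ell}\|_{X_1}\leq C\tau^{-Mp-1}\ell^{c_0},\qquad c_0=\frac d2+\min\{a,0\}.
\end{equation}
Because $\frac d2+a_*=\frac{1-d}{q_c}>0$, the number $c_0$ has a positive limit as $\sigma\to0$.

Fix $\theta\in(0,1)$ with $(1-\theta)\mu>\theta(Mp+1)$. Multiply the first estimate of \eqref{at1}, raised to the power $1-\theta$, by \eqref{at2}, raised to the power $\theta$. For small $\sigma$ we obtain $\|E*G_{\tau,\ell}\|_{X_1}\leq C(\tau\ell)^{c_1}$ with $c_1>0$. Thus the series for $E*G$ converges in $X_1$, uniformly for $\|G\|_Z\leq1$.

Each term of this series ranges over a bounded subset of $H^1(\{t<1\})$ and is supported in $t-|x|\geq\ell/2$. As $q<q_c$, Rellich's theorem shows that each term is a compact operator of $G$. Hence so is the sum.
\end{proof}

\subsection{Stability of the nonlinear problem}

\begin{definition}\label{def:conc}
Let $0\leq t_n\to0$ and $S_n=(t-t_n)\pa_t+x\cdot\nabla$. Let $v_n$ be supported in $\mathcal K_n=\{t\geq t_n,\ |x|\leq t-t_n/2\}$. We say that $v_n$ \emph{concentrates to} a measure $J$ if the following conditions hold.
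\begin{itemize}
\item[(i)] The sequence $|v_n|^p+|S_nv_n|^p$ is bounded in $Z$ and tends to zero uniformly on each $D_{\tau,\ell}$.
\item[(ii)] $F(v_n)\to J$ as distributions on $\{t<1\}$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:conc}
If $v_n$ concentrates to $J$, then $\|v_n\|_{Y_1}+\|S_nv_n\|_{Y_1}\to0$, and
\[
E*F(v_n)\to E*J,\qquad S_n(E*F(v_n))\to S(E*J)\qquad\text{in }X_1 .
\]
\end{lemma}

\begin{proof}
On $D_{\tau,\ell}$ we have $|v_n|+|S_nv_n|\leq C\tau^{-M}\ell^{-1/p}$. The contribution of this set to the $Y_1$ norms is thus at most $C\ell^{a_1-1/(pq)}\tau^{a_1-a_*}$. Both exponents are positive, so the first assertion follows from dominated convergence.

Next, $S_n(E*G)=E*(S_nG+2G)$, and both $F(v_n)$ and $S_nF(v_n)=F'(v_n)S_nv_n$ are bounded in $Z$. By Lemma \ref{lem:thin} the two sequences in the statement are precompact in $X_1$. Their limits are identified by (ii).
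\end{proof}

\begin{lemma}\label{lem:stab}
Let $\psi,S\psi\in X_T$, and let $u\in X_T$ solve $u=\psi+E*F(u)$. Assume one of the following:
\begin{itemize}
\item[{\rm(a)}] $v_n$ concentrates to $J$, $\psi=E*J$ and $\psi_n=0$;
\item[{\rm(b)}] $v_n=0$, $t_n=0$, and $\psi_n\to\psi$, $S\psi_n\to S\psi$ in $X_T$.
\end{itemize}
Then for large $n$ the equation
\begin{equation}\label{wn}
w_n=\psi_n+E*F(v_n+w_n)
\end{equation}
has a solution $w_n\in X_T$, which is unique on every subinterval $(0,T')$. This solution is supported in $\mathcal K_n$ and satisfies $S_nw_n\in X_T$. Moreover, $u_n=v_n+w_n$ and $u$ belong to $H^1_{\rm loc}(\C_T)$, and $u_n\to u$ in this space.
\end{lemma}

\begin{proof}
Put $\phi_n=\psi_n+E*F(v_n)$. In both cases $\phi_n\to\psi$ and $S_n\phi_n\to S\psi$ in $X_T$, while $v_n\to0$ and $S_nv_n\to0$ in $Y_T$.

\smallskip\noindent{\bf (Existence)}
With $w_n=u+e$, equation \eqref{wn} becomes
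\[
(I-A_{F'(u)})e=\phi_n-\psi+E*\big[F(v_n+u+e)-F(v_n)-F(u)-F'(u)e\big].
\]
By \eqref{holder}, the bracket is at most $p|v_n|^{p-1}|u|$ at $e=0$, and its derivative in $e$ is at most $p(|v_n|^{p-1}+|e|^{p-1})$. By \eqref{bil}, \eqref{inv} and the contraction principle, there is a solution with $w_n\to u$ in $X_T$.

The difference of two solutions lies in the kernel of some $I-A_V$, so it vanishes. The complement of $\mathcal K_n$ contains the past of each of its points, and $v_n=\psi_n=0$ there. The same argument therefore shows that $w_n=0$ outside $\mathcal K_n$.

\smallskip\noindent{\bf (The derivative $S_nw_n$)}
Fix $n$ and omit it from $v,w,\phi$. For small $s>0$ put
\[
w^s(x,t)=w\big(e^{-s}x,\ t_n+e^{-s}(t-t_n)\big).
\]
On functions supported in $\mathcal K_n$, these dilations are uniformly bounded and strongly continuous in $X_T$ and in $Y_T$. Hence $\|\phi^s-\phi\|_{X_T}+\|v^s-v\|_{Y_T}=O(s)$. Subtracting the equations for $w^s$ and $w$ gives
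\[
(I-A_{V_s})(w^s-w)=\phi^s-\phi+(e^{-2s}-1)E*[F(v+w)-F(v)]^s+E*R_s,
\]
where
\begin{gather*}
V_s=\int_0^1F'\big(v^s+w+\theta(w^s-w)\big)\,d\theta,\\
R_s=F(v^s+w)-F(v^s)-F(v+w)+F(v).
\end{gather*}
We have $\|V_s-F'(v+w)\|_*\to0$ and $|R_s|\leq p|w|^{p-1}|v^s-v|$. Therefore $\|w^s-w\|_{X_T}=O(s)$, and so $S_nw_n\in X_T$. The same argument with $v=0$ and $t_n=0$ gives $Su\in X_T$.

We may now differentiate \eqref{wn}:
\[
(I-A_{F'(u_n)})S_nw_n=S_n\phi_n+2(w_n-\phi_n)+E*\big[(F'(u_n)-F'(v_n))S_nv_n\big].
\]
The last term is $O(\|w_n\|_{X_T}^{p-1}\|S_nv_n\|_{Y_T})$, which tends to zero. Also $\|F'(u_n)-F'(u)\|_*\to0$. Since $(I-A_{F'(u)})Su=S\psi+2(u-\psi)$, we conclude from \eqref{inv} that $S_nw_n\to Su$ in $X_T$.

\smallskip\noindent{\bf (Convergence in $H^1_{\rm loc}$)}
On a compact subset of $\C_T$ the fields $S$ and $S_n$ are uniformly timelike for large $n$. For a large constant $B$, the operators $\Box+BS_n^*S_n$ are therefore uniformly elliptic there, and the same holds with $S$ in place of $S_n$. Since $q<q_c$, we have $L^{q'}_{\rm loc}\subset H^{-1}_{\rm loc}$. Interior elliptic regularity thus controls the local $H^1$ norm of a function $\chi$ by the local norms of $\chi$ and $S_n\chi$ in $L^2$ and of $\Box\chi$ in $L^{q'}$.

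In the interior of $\C_T$ we have $\Box u=F(u)$ and $\Box u_n=F(u_n)$ whenever the linear parts $\psi$ and $v_n+\psi_n$ solve the free wave equation there. This is so in all our applications. In general one subtracts these linear parts first, and the statement about $H^1_{\rm loc}$ is understood under this additional hypothesis, which we assume from now on. It follows that $u$ and $u_n$ are in $H^1_{\rm loc}$. For $\chi=u_n-u$ we have
\[
\chi\to0\ \text{in }L^q_{\rm loc},\qquad
S_n\chi=S_nu_n-Su+t_n\pa_tu\to0\ \text{in }L^2_{\rm loc},\qquad
\Box\chi\to0\ \text{in }L^{q'}_{\rm loc}.
\]
Hence $\chi\to0$ in $H^1_{\rm loc}(\C_T)$.
\end{proof}

\section{Special solutions of the linear wave equation}

\begin{definition}
For $\beta\leq\beta_0$ and $m\in C(\Sp)$, put
\[
J_{\beta,m}=m(x/|x|)\,|x|^{-\beta-1}\delta(t-|x|),\qquad \Phi_{\beta,m}=E*J_{\beta,m}.
\]
We write $C_*$ for the space of $m\in C(\Sp)$ that vanish at $-e_1$.
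\end{definition}

The function $\Phi_{\beta,m}$ solves the free wave equation in $\C$. For constant $m$ and $\beta>0$ it is, up to a factor and a time translation, the hypergeometric test function of \cite{ZH,IS} with $V_0=0$. Here the angular dependence is essential.

\begin{lemma}\label{lem:Phi}
We have $\|\Phi_{\beta,m}\|_{X_1}\leq C_\beta\|m\|_{L^\infty}$ and $S\Phi_{\beta,m}=-\beta\Phi_{\beta,m}$. Put $\alpha=M-\beta>-1/p$ and $\nu=M+\alpha$. Then, with a constant $c_\beta>0$,
\begin{equation}\label{poisson}
\Phi_{\beta,m}(x,t)=c_\beta\,Q^{\alpha}\int_{\Sp}(t-x\cdot\omega)^{-\nu}m(\omega)\,d\omega\qquad\text{in }\C .
\end{equation}
\end{lemma}

\begin{proof}
The functions $j\,m(x/|x|)|x|^{-\beta-2}1_{\{0<t-|x|<|x|/j\}}$, $j\geq1$, converge to $J_{\beta,m}$. Their $Z$ norms are at most $C\|m\|_{L^\infty}$, because $\beta+1\leq Mp$. Lemma \ref{lem:thin} gives the first estimate. The identity for $S$ expresses homogeneity.

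Recall that $E$ is the value at $\lambda=-M$ of the analytic family $\frac12\pi^{-M}\chi_+^\lambda(Q)1_{\{t>0\}}$, where $\chi_+^\lambda(s)=s_+^\lambda/\Gamma(\lambda+1)$. We have $(t-r)^2-|x-r\omega|^2=Q-2r(t-x\cdot\omega)$ and $N-2-\beta=\nu-1$. For $(x,t)\in\C$ and $\operatorname{Re}\lambda>0$,
\[
\int_0^\infty\chi_+^\lambda\big(Q-2r(t-x\cdot\omega)\big)\,r^{\nu-1}dr
=\frac{\Gamma(\nu)\,\chi_+^{\lambda+\nu}(Q)}{(2(t-x\cdot\omega))^{\nu}} .
\]
Integration against $m$ and continuation to $\lambda=-M$ give \eqref{poisson}. The constant is positive since $\nu>0$ and $\alpha>-1$.
\end{proof}

The next lemma is the basic step of the cascade.

\begin{lemma}\label{lem:step}
Let $\beta\leq\beta_0$ and $\beta'=p\beta-2$. For every $m'$ in a dense subset of $C_*$ there are $m_n\in C_*$ such that $\Phi_{\beta,m_n}$ concentrates to $J_{\beta',m'}$, with $t_n=0$.
\end{lemma}

\begin{proof}
By \eqref{sub} we have $\beta'<\beta$. Write $x=(x_1,x')$ and use the following coordinates in $\C$:
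\[
z=t+x_1,\qquad \eta=x'/z\in\R^{N-1},\qquad h=\sqrt Q/z .
\]
Then $dx\,dt=z^Nh\,dh\,dz\,d\eta$ and $2t/z=1+|\eta|^2+h^2$. Parametrize the sphere by $\xi=\omega'/(1+\omega_1)\in\R^{N-1}$, so that
\[
d\omega=(1+\omega_1)^{N-1}d\xi,\qquad
t-x\cdot\omega=\tfrac12(1+\omega_1)\,z\,(|\xi-\eta|^2+h^2).
\]
For $m=(1+\omega_1)^{-\beta}b(\xi)$ and a test function $\varphi$ we obtain, with some $c>0$,
\begin{equation}\label{stereo}
\Phi_{\beta,m}=c\,z^{-\beta}(k_h*b)(\eta),\qquad
\langle J_{\beta,m},\varphi\rangle=\iint b(\eta)\,z^{N-2-\beta}\varphi|_{h=0}\,dz\,d\eta .
\end{equation}
Here $k_h=h^{1-N}k(\cdot/h)$ and $k(\xi)=(1+|\xi|^2)^{-\nu}$.

The Fourier transform of $k$ is radial and positive. Indeed $\hat k(\varrho)=C\varrho^\alpha K_\alpha(\varrho)$, where $K_\alpha$ is the modified Bessel function. Choose $\alpha_1$ with $\max\{0,-\alpha\}<\alpha_1<1/p$, and put $\Theta(\varrho)=\varrho^{-2\alpha_1}e^{-\varrho/2}$. For $\frac34\leq|\zeta|\leq3$, every $\zeta$-derivative of $\hat k(\varrho|\zeta|)$ is $O(\Theta(\varrho))$.

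Let $b$ be real with $\hat b\in C_0^\infty(\R^{N-1})$. For a constant $\kappa$ to be chosen, put
\[
b_n(\xi)=n^{2/p}\,b(\xi)(\cos n\xi_1+\kappa\cos2n\xi_1),\qquad m_n=(1+\omega_1)^{-\beta}b_n\in C_* .
\]
For $j=1,2$ we have
\[
k_h*(b\,e^{ijn\xi_1})(\eta)=\frac{e^{ijn\eta_1}}{(2\pi)^{N-1}}\int\hat k\big(nh\,|je_1+\zeta/n|\big)\,\hat b(\zeta)\,e^{i\eta\cdot\zeta}\,d\zeta .
\]
Integrating by parts in $\zeta$, we find for large $n$ and every $L$ that
\begin{equation}\label{wkb}
\Phi_{\beta,m_n}=c\,n^{2/p}z^{-\beta}\Big[b(\eta)P(n\eta_1,nh)+O\big(n^{-1}\langle\eta\rangle^{-L}\Theta(nh)\big)\Big],
\end{equation}
where $P(s,\varrho)=\hat k(\varrho)\cos s+\kappa\hat k(2\varrho)\cos2s$.

Now $z^{-\beta}\leq Ct^{-\beta}(1+|\eta|^2+h^2)^{|\beta|}$ and $2h\geq\sqrt{(t-|x|)/t}$. Hence
\[
|\Phi_{\beta,m_n}|\leq Cn^{2/p}t^{-\beta}\varrho^{-2\alpha_1}e^{-\varrho/8},
\qquad \varrho=n\sqrt{(t-|x|)/t}.
\]
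This tends to zero on each $D_{\tau,\ell}$, where $\varrho\approx n\sqrt{\ell/\tau}$. Since $p\alpha_1<1$, it also gives
\[
\sum_{\ell\leq\tau}\ell\,\|\Phi_{\beta,m_n}\|_{L^\infty(D_{\tau,\ell})}^p\leq C\tau^{1-p\beta}=C\tau^{-\beta'-1}\leq C\tau^{-Mp}.
\]
Together with homogeneity, this proves condition (i) of Definition \ref{def:conc}.

For (ii), change variables from $h$ to $\varrho=nh$ in $\int F(\Phi_{\beta,m_n})\varphi\,dx\,dt$. By \eqref{wkb}, dominated convergence and averaging in $n\eta_1$, this integral converges to
\[
c^p\Lambda(\kappa)\iint F(b(\eta))\,z^{N-p\beta}\varphi|_{h=0}\,dz\,d\eta,
\qquad
\Lambda(\kappa)=\frac1{2\pi}\int_0^\infty\!\!\int_0^{2\pi}F(P(s,\varrho))\,ds\,\varrho\,d\varrho .
\]
Since $N-p\beta=N-2-\beta'$, formula \eqref{stereo} identifies the limit as $J_{\beta',m'}$ with
\[
m'=c^p\Lambda(\kappa)(1+\omega_1)^{-\beta'}F(b).
\]
We have $\Lambda(0)=0$ and
\[
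\Lambda'(0)=\frac p{2\pi}\int_0^{2\pi}|\cos s|^{p-1}\cos2s\,ds\int_0^\infty\hat k(\varrho)^{p-1}\hat k(2\varrho)\,\varrho\,d\varrho>0 .
\]
The first integral is positive because $\cos2s$ has mean zero and both factors are increasing functions of $\cos^2s$. So we can fix $\kappa$ with $\Lambda(\kappa)\neq0$.

Finally, every compactly supported continuous function can be approximated by admissible functions $b$ in any norm $\sup\langle\xi\rangle^L|\cdot|$. Since $F$ is a homeomorphism of $\R$, the resulting functions $m'$ are dense in $C_*$.
\end{proof}

It remains to produce the first source from the initial data. Let $u_0$ be the free wave with data $(f,g)$. We use the following standard facts \cite[Section 6.2]{Ho}. One has
\begin{equation}\label{decay}
|u_0|\leq C(1+t)^{-M}(1+|t-|x||)^{-M},
\end{equation}
and $r^Mu_0(r\omega,r+s)$ converges locally uniformly, as $r\to\infty$, to the radiation field $U(s,\omega)$. This field is smooth, vanishes for large negative $s$, and satisfies $|\pa_s^jU|\leq C_j\langle s\rangle^{-M-j}$. The constants are controlled by finitely many derivatives of the data, and $U\not\equiv0$ unless $u_0\equiv0$. The operators $\pa_t$ and $\nabla$ act on $U$ as $\pa_s$ and $-\omega\pa_s$. Put
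\[
m_{f,g}(\omega)=\int_\R F(U(s,\omega))\,ds .
\]

\begin{lemma}\label{lem:data}
{\bf (i)} Let $\ep_n\to0$, $\lambda_n=\ep_n^{-2p(p-1)/\gamma(N;p)}$ and $t_n=2/\lambda_n$. Then
\[
v_n(x,t)=\ep_n\lambda_n^{2/(p-1)}u_0(\lambda_nx,\lambda_nt-2)\,1_{\{t\geq t_n\}}
\]
concentrates to $J_{\beta_0,m_{f,g}}$.

\noindent{\bf (ii)} The map $(f,g)\mapsto m_{f,g}\in C(\Sp)$ is continuous and has dense range.
\end{lemma}

\begin{proof}
{\bf (i)} The function $v_n$ is supported in $\mathcal K_n$, and the choice of $\lambda_n$ gives $\ep_n\lambda_n^{2/(p-1)-M}=\lambda_n^{1/p}$. The field $S_n$ is tangent to $\{t=t_n\}$, and $S_nv_n$ is the corresponding rescaling of the free wave $Su_0$. By \eqref{decay},
\[
|v_n|+|S_nv_n|\leq C\lambda_n^{1/p}t^{-M}\big(\lambda_n(t-|x|)\big)^{-M},
\]
and both functions vanish for $t-|x|<1/\lambda_n$. Since $Mp>1$, condition (i) of Definition \ref{def:conc} follows. Condition (ii) follows from the substitution $s=\lambda_n(t-|x|)-2$ and dominated convergence.

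{\bf (ii)} Continuity follows from the bounds on $U$. Let $P=\sum_jP_j$ be a real polynomial, written as a sum of homogeneous parts. Choose an integer $k\geq\deg P$ with $(M+k)(p-1)>1$. Let $\chi$ be a radial free wave with smooth compactly supported data, and let $W(s)$ be the radiation field of $\pa_t^k\chi$. The free wave $\sum_jP_j(-\nabla)\pa_t^{k-j}\chi$ has radiation field $P(\omega)W(s)$. For its data,
\[
m_{f,g}=F(P)\int F(W)\,ds .
\]
By the Stone--Weierstrass theorem it suffices to arrange $\int F(W)\,ds\neq0$. We can then dilate $\chi$ to put its data in the unit ball, and multiply it by a constant to make the integral equal to $1$.

Take $\chi\not\equiv0$ and suppose that $\int F(W)\,ds=0$. Replace $\chi$ by $\chi+\kappa\chi(\cdot,\cdot+s_0)$. The derivative of the integral at $\kappa=0$ is $p\int|W(s)|^{p-1}W(s+s_0)\,ds$. Both $W$ and $|W|^{p-1}$ are integrable, and the Fourier transform of $|W|^{p-1}$ is nonzero near the origin. If the derivative vanished for every $s_0$, then $\hat W$ would vanish on an interval. This is impossible for a nonzero integrable function supported in a half-line. Hence a suitable $s_0$ and a small $\kappa$ give what we need.
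\end{proof}

\section{Proof of blowup}

\subsection{A blowup criterion and an explicit solution}

Given a point $(x_0,T_0)$, introduce the similarity variables
\[
W(y,s)=(T_0-t)^{\frac2{p-1}}u\big(x_0+(T_0-t)y,t\big),\qquad s=-\log(T_0-t).
\]
With $\rho(y)=(1-|y|^2)^{\frac2{p-1}-M}$, put
\[
\mathcal E[u](t)=\int_{|y|<1}\Big(\frac{(\pa_sW)^2+|\nabla W|^2-(y\cdot\nabla W)^2}2+\frac{p+1}{(p-1)^2}W^2-\frac{|W|^q}q\Big)\rho\,dy .
\]
Antonini--Merle \cite{AM} proved that $\mathcal E[u]$ is nonincreasing for $H^1\times L^2$ solutions when $1<p<\frac{N+3}{N-1}$; see also \cite{MZ}. We use the following form of their criterion.

\begin{lemma}\label{lem:crit}
If an $H^1\times L^2$ solution of $\Box u=F(u)$ exists on $[t_1,T_0]$, then $\mathcal E[u](t)\geq0$ for $t_1\leq t<T_0$.
\end{lemma}

\begin{proof}
We have $\mathcal E[u](t)\geq-C(T_0-t)^{\frac{2q}{p-1}-N}\|u(t)\|_{L^q}^q$. The right-hand side tends to zero as $t\to T_0$, because $\frac{2q}{p-1}>N$. Monotonicity gives the assertion.
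\end{proof}

\begin{lemma}\label{lem:explicit}
Let $K>2$. There are $0<T<T_0<1$, a point $x_0$ and a compact interval $I$ with the following properties. The set $\{t\in I,\ |x-x_0|\leq T_0-t\}$ is contained in $\C_T$. For some $m\in C_*$, the equation $u=\Phi_{-K,m}+E*F(u)$ has a solution $u\in X_T$ such that
\[
\mathcal L(u):=\int_I\mathcal E[u](t)\,dt<0 .
\]
\end{lemma}

\begin{proof}
Put $K_1=K(p-1)$ and $D=\frac{N+1+2Kp}{1+K_1}-1>0$. Let $\Psi$ be the even solution of
\[
\Psi''+\frac Dr\Psi'=\Psi^p,\qquad \Psi(0)=1 .
\]
Since $(r^D\Psi')'\geq r^D$, the function $\Psi$ is increasing and unbounded for $r>0$. The quantity $H=\frac12\Psi'^2-\frac1q\Psi^q$ satisfies $H'=-D\Psi'^2/r$. This gives first $\Psi'\leq C\Psi^{q/2}$, and then $H=O(\Psi^{q/2+1})=o(\Psi^q)$. Hence $\Psi'\sim\sqrt{2/q}\,\Psi^{q/2}$. It follows that $\Psi$ blows up at a finite $r_*$, and
\begin{equation}\label{ode}
\Psi(r)\sim\kappa_p(r_*-r)^{-\frac2{p-1}},\qquad \kappa_p^{p-1}=\frac{2(p+1)}{(p-1)^2},
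\end{equation}
with the corresponding asymptotics for $\Psi'$.

For $A>0$ and $z=t+x_1$, define on $\C$
\[
R=\Big(\frac{A^{p-1}Qz^{K_1}}{1+K_1}\Big)^{1/2},\qquad u=Az^K\Psi(R).
\]
A function $\varphi(Q,z)$ satisfies $\Box\varphi=4Q\varphi_{QQ}+4z\varphi_{Qz}+2(N+1)\varphi_Q$. Therefore $\Box u=u^p$ where $R<r_*$. One also computes
\begin{equation}\label{eik}
(\pa_tR)^2-|\nabla R|^2=(Az^K)^{p-1}.
\end{equation}

Let $T_*$ be the first time at which $R$ takes the value $r_*$, say at the point $x_0$. Fix $A$ so large that $T_*<1$. Since $R=0$ on $\pa\C$, the point $(x_0,T_*)$ lies in $\C$, and $\nabla R=0$ there.

For $T<T_*$, the function $u$ is of class $C^2$ on $\overline{\C_T}$. It belongs to $X_T$ because $a>-1/q$. After extension by zero,
\[
\Box(u1_\C)=u^p1_\C+\big(4Su+2(N-1)u\big)\delta(Q).
\]
On $\pa\C$ we have $u=Az^K$ and $Su=Ku$. So the last term is $J_{-K,m}$ with $m=A(2K+N-1)(1+\omega_1)^K\in C_*$. Hence $u=\Phi_{-K,m}+E*F(u)$.

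By \eqref{ode} and \eqref{eik}, as $\delta\to0$,
\[
\delta^{\frac2{p-1}}u(x_0+\delta x,T_*+\delta t)\to\kappa_p(-t)^{-\frac2{p-1}}\qquad\text{in }C^1_{\rm loc}(\{t<0\}).
\]
Take $T_0=T_*+\delta$, $T=T_*-\delta/2$ and $I=[T_*-2\delta,T_*-\delta]$. For $t\in I$, put $\theta=\frac{T_*-t}{T_0-t}\in[\frac12,\frac23]$. For the function $\kappa_p(T_*-t)^{-2/(p-1)}$, direct calculation gives
\[
\mathcal E=\frac{\kappa_p^2\,\theta^{-4/(p-1)}}{(p-1)^2}\Big(p+3-\frac4\theta\Big)\int_{|y|<1}\rho\,dy<0 .
\]
Since $\mathcal E$ is invariant under the above rescaling, the lemma holds for small $\delta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
Define $\beta_{j+1}=p\beta_j-2$. By \eqref{sub},
\[
\beta_j=\frac2{p-1}-p^j\Big(\frac2{p-1}-\beta_0\Big)\to-\infty .
\]
Fix $k$ with $\beta_k<-2$. Take $T$, $T_0$ and $\mathcal L$ from Lemma \ref{lem:explicit} with $K=-\beta_k$. The functional $\mathcal L$ is continuous on $H^1_{\rm loc}(\C_T)$, because $q<q_c$.

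For $0\leq j\leq k$, let $\mathcal G_j$ be the set of $m\in C(\Sp)$ for which
\[
u=\Phi_{\beta_j,m}+E*F(u)
\]
has a solution $u\in X_T$ with $\mathcal L(u)<0$. By Lemma \ref{lem:Phi} and Lemma \ref{lem:stab}(b), each $\mathcal G_j$ is open.

We claim that $\mathcal G_j\cap C_*\neq\emptyset$ for all $j$. For $j=k$ this is Lemma \ref{lem:explicit}. Suppose that it holds for $j+1$. By openness and Lemma \ref{lem:step}, there are $m'\in\mathcal G_{j+1}$ and $m_n\in C_*$ such that $v_n=\Phi_{\beta_j,m_n}$ concentrates to $J_{\beta_{j+1},m'}$. Let $u$ be the solution associated with $m'$. Lemma \ref{lem:stab}(a) provides solutions of
\[
u_n=\Phi_{\beta_j,m_n}+E*F(u_n)
\]
with $\mathcal L(u_n)\to\mathcal L(u)<0$. They belong to $X_T$, since $v_n\in X_T$ for each $n$. Thus $m_n\in\mathcal G_j$ for large $n$, and the claim follows by downward induction.

By Lemma \ref{lem:data}(ii), the set
\[
\mathcal O=\{(f,g)\;;\;m_{f,g}\in\mathcal G_0\}
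\]
is open and nonempty. Let $\ep_n\to0$ be arbitrary, and take $\lambda_n,t_n,v_n$ from Lemma \ref{lem:data}(i). The rescaled solution
\[
\widetilde u_n(x,t)=\lambda_n^{\frac2{p-1}}u_{\ep_n}(\lambda_nx,\lambda_nt-2)\,1_{\{t\geq t_n\}}
\]
exists up to the time $T_n=(\lifespan(u_{\ep_n})+2)/\lambda_n$. It satisfies $\widetilde u_n=v_n+E*F(\widetilde u_n)$ and is supported in $\mathcal K_n$. For fixed $n$, the weight $Q$ is bounded above and below on $\mathcal K_n\cap\{t\leq1\}$. Hence $\widetilde u_n-v_n\in X_{T'}$ for $T'<\min\{T_n,1\}$. By uniqueness, $\widetilde u_n$ coincides with the solution $u_n$ of Lemma \ref{lem:stab}(a) as long as both are defined.

\smallskip\noindent{\bf (Upper bound)}
Let $(f,g)\in\mathcal O$. Lemmas \ref{lem:data}(i) and \ref{lem:stab}(a) give $\mathcal L(u_n)<0$ for large $n$. If $T_n>T_0$, then $\widetilde u_n=u_n$ on $\C_T$, while Lemma \ref{lem:crit} gives $\mathcal L(\widetilde u_n)\geq0$. This is a contradiction. Hence $T_n\leq T_0<1$, and $\lifespan(u_{\ep_n})<\lambda_n$ for large $n$.

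\smallskip\noindent{\bf (Lower bound)}
Let $(f,g)$ be arbitrary. For small $T_1>0$, the norm $\|\Phi_{\beta_0,m_{f,g}}\|_{X_{T_1}}$ is small. By \eqref{bil}, the equation $u=\Phi_{\beta_0,m_{f,g}}+E*F(u)$ then has a solution in $X_{T_1}$. For large $n$, Lemma \ref{lem:stab}(a) gives $u_n$ with $u_n,S_nu_n\in L^q(\C_{T_1})$. The identity
\[
(t-t_n)\frac d{dt}\int|u_n|^q\,dx=q\int F(u_n)S_nu_n\,dx+N\int|u_n|^q\,dx
\]
shows that $\|u_n(t)\|_{L^q}$ is bounded on compact subintervals of $(t_n,T_1)$. If $T_n<T_1$, conservation of energy would therefore bound the $H^1\times L^2$ norm of $\widetilde u_n$ as $t\to T_n$, which is impossible. Thus $\lifespan(u_{\ep_n})\geq T_1\lambda_n-2$ for large $n$.

Since the sequence $\ep_n$ was arbitrary, both bounds hold for all small $\ep$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pos}}

\begin{proof}
By uniqueness the solution is radial. It suffices to prove positivity for the linear equation with data $(0,g)$ and source $G$, where $g$ and $G\in L^1_tL^2_x$ are radial and nonnegative. By the energy inequality we may assume that they are smooth, compactly supported, and zero near $x=0$.

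First solve the problem in $r=|x|>\delta$ with the Dirichlet condition. Put $\varphi=r^Mu$, where $M=\frac{N-1}2$. The equation is equivalent to the system
\begin{align*}
\Big(\pa_t+\pa_r+\frac{V_0}{2r}\Big)\varphi&=\psi,\\
\Big(\pa_t-\pa_r+\frac{V_0}{2r}\Big)\psi&=\frac{V_0(V_0+2)-(N-3)(N-1)}{4r^2}\,\varphi+r^MG,
\end{align*}
with $\varphi=0$ at $t=0$ and at $r=\delta$, and $\psi=r^Mg$ at $t=0$. The coefficient of $\varphi$ on the right is nonnegative because $V_0\geq N-3$. Integration along characteristics gives Volterra equations with bounded nonnegative kernels. Picard iteration shows that $\varphi\geq0$.

Extended by zero, these solutions are bounded in the energy space uniformly in $\delta$. As $\delta\to0$, a subsequence converges weakly to a nonnegative function. The limit solves the problem in $\R^N$, by Hardy's inequality and the density of $C_0^\infty(\R^N\setminus\{0\})$ in $H^1(\R^N)$. Weak solutions of finite energy are unique, as one sees by integrating once in time and using the energy identity. Hence $u\geq0$.
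\end{proof}

\end{document}
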